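\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\dx}{\;\mathrm{d}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\modulus}[1]{\left\lvert #1 \right\rvert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
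\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Aperiodicity and strong convergence]{Aperiodicity and strong convergence of positive operators that average a group action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a locally compact group $G$ act on a probability space, and let $T$ be the average of the action with respect to an adapted and strictly aperiodic probability measure $\mu$ on $G$. The powers of the positive operator $T$ converge weakly on $L^2$, and a question that goes back to Derriennic and Lin asks whether they converge strongly. We show that the answer is negative, even if $\mu$ has full support and $T$ maps every non-zero positive function to a strictly positive one. The group can be an increasing union of compact open subgroups, or it can be compactly generated. On the other hand, we show that the answer is positive, for every unitary representation, on all real Lie groups, all almost connected groups and all solvable groups.

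In the counterexamples, small and rarely applied rotations carry a vector to infinity with almost no loss of norm. For Lie groups we split the representation along the ideals of the Lie algebra and then combine the Mautner phenomenon with the decay of concentration functions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation}

The powers of a stochastic matrix converge if and only if the matrix is \emph{aperiodic}, i.e., has no unimodular eigenvalue other than $1$. On $L^p$-spaces, aperiodicity can often be read off from the supports of functions: Gl\"uck showed that a positive and power bounded operator $T$ is aperiodic if $\supp(Tf) \supseteq \supp(f)$ for all $f \ge 0$ \cite[Theorem~1.1]{Glueck}. The step from aperiodicity to strong convergence of the powers requires some compactness. In \cite[Theorem~2.13]{Glueck} it comes from a strictly positive fixed point and the assumption that a power of $T$ is AM-compact, for instance an integral operator.

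The transition operator of a random walk with a singular step distribution does not have such a property, in general. What one has instead is the local compactness of the underlying group, and it is an old question whether this is enough. We answer this question in the present article.

\subsection*{Operators that average a group action}

Let $G$ be a locally compact group; all such groups are assumed to be Hausdorff and second countable. A Borel probability measure $\mu$ on $G$ is \emph{adapted} if its support generates a dense subgroup, and \emph{strictly aperiodic} if its support is not contained in a coset of a proper closed normal subgroup. We call $\mu$ \emph{aperiodic} if it has both properties. Every measure with $\supp \mu = G$ is aperiodic.

For a strongly continuous unitary representation $U$ of $G$ on a Hilbert space we set
\begin{align*}
	U(\mu) v := \int_G U(g) v \dx\mu(g).
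\end{align*}
The main example is the Koopman representation $U(g)f = f \circ g^{-1}$ of a measure preserving action of $G$ on a standard probability space. In this case we denote the average by $T_\mu$. It is a doubly stochastic operator, and thus a positive contraction on $L^p$ for each $p \in [1,\infty)$.

For adapted $\mu$, strict aperiodicity is precisely the condition under which all operators $U(\mu)$ are aperiodic, and it implies that their powers converge weakly \cite{DerriennicLin, LinWittmann1995}. The following question goes back to the work of Derriennic and Lin from 1989 \cite{DerriennicLin}; see also \cite{JRT, LinWittmann1994, LinWittmann1995}.
\begin{quote}
	\emph{If $\mu$ is aperiodic, does $U(\mu)^n$ converge strongly for every unitary representation $U$ of $G$?}
\end{quote}
Our first theorem gives a negative answer, already for Koopman representations. We denote the group of $2$-adic integers by $\bbZ_2$.

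\begin{theorem}
	\label{thm:main-counter}
	Let $\varepsilon \in (0,\frac12)$. There exist a locally compact group $G$, a probability measure $\mu$ with $\supp \mu = G$, and a measure preserving action of $G$ on a standard probability space such that $T := T_\mu$ has the following properties:
	\begin{enumerate}[label=\upshape(\alph*)]
		\item
		One has $Tf > 0$ almost everywhere for each non-zero $0 \le f \in L^1$.

		\item
		There is an orthonormal sequence $(e_n)_{n \ge 0}$ in $L^2$ such that $\norm{T^n e_0 - e_n}_2 \le \varepsilon$ for all $n \ge 0$.

		\item
		There is no $p \in [1,\infty)$ for which $T^n$ converges strongly on $L^p$.
	\end{enumerate}
	The group $G$ can be chosen to contain $\bbZ_2$ as an open subgroup and, in addition, to have either one of the following properties: it is an increasing union of compact open subgroups; it is compactly generated.
\end{theorem}

Groups of the first kind are amenable and unimodular. Both the measure and the operator spread supports as far as is possible. In particular, $T$ satisfies all assumptions of \cite[Theorem~2.13]{Glueck} except for the AM-compactness.

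\subsection*{Groups on which aperiodicity implies convergence}

The groups in Theorem~\ref{thm:main-counter} are one-dimensional $2$-adic Lie groups. Our second theorem shows, among other things, that nothing of this kind happens on real Lie groups. No regularity or moment condition is imposed on the measure.

\begin{theorem}
	\label{thm:main-positive}
	Let $\mu$ be an aperiodic probability measure on a locally compact group $G$, and assume that one of the following conditions holds:
	\begin{enumerate}[label=\upshape(\alph*)]
		\item
		There is a compact normal subgroup $K$ such that $G/K$ is a real Lie group.

		\item
		The group $G$ is solvable.

		\item
		The group $G$ has an open torsion subgroup.
	\end{enumerate}
	Then, for every unitary representation $U$ of $G$, the powers $U(\mu)^n$ converge strongly to the orthogonal projection onto the $G$-fixed vectors. In particular, for every measure preserving action of $G$ on a standard probability space and each $p \in [1,\infty)$, the powers $T_\mu^n$ converge strongly on $L^p$.
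\end{theorem}

The Lie group in~(a) may have infinitely many components. By the Gleason--Yamabe theorem \cite{MontgomeryZippin}, condition~(a) holds for every connected group and, more generally, for every \emph{almost connected} group, i.e., whenever the quotient by the identity component $G^0$ is compact.

If only an abelian profinite open subgroup is prescribed, we can say exactly when counterexamples exist.

\begin{corollary}
	\label{cor:dichotomy}
	For a metrizable abelian profinite group $K$ the following are equivalent:
	\begin{enumerate}[label=\upshape(\roman*)]
		\item
		The conclusion of Theorem~\ref{thm:main-positive} holds for every aperiodic measure on every locally compact group that contains $K$ as an open subgroup.

		\item
		The group $K$ is a torsion group.
	\end{enumerate}
\end{corollary}

\subsection*{Organization of the article}

Section~\ref{section:counter} contains a criterion for non-convergence and the two constructions which prove Theorem~\ref{thm:main-counter}. Theorem~\ref{thm:main-positive} and Corollary~\ref{cor:dichotomy} are proved in Section~\ref{section:positive}.

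\subsection*{Related literature}

For compact groups, strong convergence is a form of the Kawada--It\^o theorem \cite{KawadaIto}. It is also known if $\mu$ is spread out, if the random walk is recurrent, if $G$ has small conjugation invariant neighbourhoods of the identity (which includes abelian and discrete groups), and if $G$ is nilpotent; see \cite{DerriennicLin, JRT, LinWittmann1994, LinWittmann1995}. For the regular representation the question amounts to the concentration function problem, which was solved by Jaworski, Rosenblatt and Willis \cite{JRW}. Their theorem also takes care of representations whose matrix coefficients vanish at infinity, such as those in \cite{HoweMoore}. We are not aware of an earlier counterexample, nor of an earlier proof for general connected or solvable groups.

For operators that do not come from a group action, it is known that support conditions alone do not force convergence. Lin \cite{Lin2000} showed that a positive contraction on $L^1$ which overlaps supports need not be completely mixing, although it is so if it is a convolution operator on a compact or an abelian group.

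Several ideas below are borrowed. The slow rotation in the proof of Theorem~\ref{thm:criterion} is modelled on Berg's gradual exchange technique \cite{Berg}; our point is that such a rotation can be produced by averaging, with a summable loss. The arguments in Lemmas~\ref{lem:dense} and~\ref{lem:easy} are essentially those of \cite{DerriennicLin, LinWittmann1995}. The way in which we obtain fixed vectors from unbounded sequences in the adjoint group is familiar from proofs of the Howe--Moore theorem \cite{HoweMoore}.

\subsection*{Notational conventions}

We write $\bbN = \{1,2,\dots\}$, and $\mu^k$ denotes the $k$-th convolution power of $\mu$. Representations of locally compact groups are always strongly continuous.

\section{Aperiodic operators whose powers do not converge}
\label{section:counter}

\subsection{An abstract criterion}

Both constructions rest on the following theorem, in which the topology of the group plays no role.

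\begin{theorem}
	\label{thm:criterion}
	Let $U$ be an orthogonal representation of a group $G$ on a real Hilbert space $H$, let $N \subseteq G$ be a countable subgroup and let $a \in G$. Assume that there is an orthonormal family $(x_{j,n})_{j \in \bbN,\, n \in \bbZ}$ in $H$ with the following properties:
	\begin{enumerate}[label=\upshape(\arabic*)]
		\item
		For all $n \in \bbZ$ and $s \in N$ one has, as $j \to \infty$,
		\begin{align*}
			\norm{U(a) x_{j,n} - x_{j,n+1}} \to 0
			\qquad \text{and} \qquad
			\norm{U(s) x_{j,n} - x_{j,n}} \to 0.
		\end{align*}

		\item
		If $V$ is spanned by finitely many of the vectors $x_{j,n}$, if $R: V \to V$ is orthogonal and if $\eta > 0$, then there is a probability measure $\nu$ on $N$ such that $\norm{U(\nu) v - Rv} \le \eta \norm{v}$ for all $v \in V$.
	\end{enumerate}
	Then, for each $\varepsilon > 0$, there are a probability measure $\mu$ on the coset $Na$ which charges every point of $Na$, and an orthonormal sequence $(e_n)_{n \ge 0}$, such that $\norm{U(\mu)^n e_0 - e_n} \le \varepsilon$ for all $n \ge 0$.
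\end{theorem}

We first explain how the criterion leads to Theorem~\ref{thm:main-counter}.

\begin{corollary}
	\label{cor:criterion}
	Consider an ergodic measure preserving action of a locally compact group $G$ on a standard probability space. Assume that its Koopman representation on the real space $L^2$ satisfies the assumptions of Theorem~\ref{thm:criterion} with a dense subgroup $N$. Then, for each $\varepsilon \in (0,\frac12)$, there is a probability measure $\mu$ with $\supp \mu = G$ such that $T = T_\mu$ has the properties~{\upshape(a)--(c)} in Theorem~\ref{thm:main-counter}.
\end{corollary}

\begin{proof}
	Let $\mu$ be given by Theorem~\ref{thm:criterion}. Then $\supp \mu = \overline{Na} = G$, and~(b) holds.

	Let $0 \le f \in L^1$ be non-zero. Up to a null set, $\{Tf > 0\}$ is the union of the sets $sa\{f > 0\}$ over $s \in N$. Its indicator function is thus non-zero and fixed by $N$, hence by $G$. Ergodicity now gives~(a).

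	Suppose that $T^n$ converges strongly on some $L^p$. For bounded $f$ the sequence $(T^n f)$ is uniformly bounded and converges in measure, so it converges in $L^2$. By density, $T^n$ converges strongly on $L^2$. But~(b) implies $\norm{T^n e_0 - T^m e_0}_2 \ge \sqrt{2} - 2\varepsilon$ for $n \ne m$. This proves~(c).
\end{proof}

The idea behind Theorem~\ref{thm:criterion} is as follows. If a plane is rotated by an angle $\beta$ with probability $\delta$, and is left alone otherwise, then on average it is rotated by $\delta\beta$, up to an error $\delta\beta^2$. A quarter turn thus causes a total error of order $\beta$, no matter how small $\delta$ is. Hence, a single measure can perform infinitely many quarter turns in succession.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
	Choose $k \in \bbN$ such that $7 \cdot 2^{-k} \le \varepsilon$. For $i \in \bbN$ set
	\begin{align*}
		\delta_i := 2^{-k-i}, \qquad
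		\beta_i := \frac{\pi}{2} \delta_i, \qquad
		n_1 := 0, \qquad
		n_{i+1} := n_i + \delta_i^{-2}.
	\end{align*}

	\emph{Step 1: Choice of vectors and measures.}
	We are going to choose indices $j_1 < j_2 < \dots$ and probability measures $\nu_1, \nu_2, \dots$ on $N$. Write $y_{i,n} := x_{j_i,n}$. For $l \in \bbN$, let $R_l$ be the orthogonal operator on $H$ which rotates each of the planes
	\begin{align*}
		\operatorname{span}\{y_{l,n}, y_{l+1,n}\}, \qquad n_l < n \le n_{l+1},
	\end{align*}
	by the angle $\beta_l$, from the first vector towards the second one, and which is the identity on the orthogonal complement of these planes. It depends only on $j_l$ and $j_{l+1}$. We claim that the choices can be made such that
	\begin{align}
		\label{eq:choices}
		\norm{U(a) y_{i,n} - y_{i,n+1}} \le \delta_i^3
		\qquad \text{and} \qquad
		\norm{U(\nu_l) y_{i,n} - R_l y_{i,n}} \le \delta_i^3
	\end{align}
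	for all $i,l \in \bbN$ and $0 \le n \le n_{i+1}$.

	We proceed in the order $j_1, j_2, \nu_1, j_3, \nu_2, j_4, \dots$. When $j_i$ is chosen, the measures $\nu_l$ with $l \le i-2$ are known, and for these $l$ we will have $R_l y_{i,n} = y_{i,n}$. By~(1) and dominated convergence, $U(\nu_l) x_{j,n} - x_{j,n} \to 0$ as $j \to \infty$. So every sufficiently large $j_i$ gives the first inequality in~\eqref{eq:choices}, and the second one for $l \le i-2$.

	When $\nu_l$ is chosen, $j_1, \dots, j_{l+1}$ are known. The span $V$ of the vectors $y_{i,n}$ with $i \le l+1$ and $0 \le n \le n_{l+2}$ is invariant under $R_l$. Assumption~(2) with $\eta = \delta_{l+1}^3$ thus gives the second inequality for $l \ge i-1$. This proves the claim. By using a smaller $\eta$ and perturbing $\nu_l$ slightly, we also achieve that $\nu_l$ charges every point of $N$.

	Let $\nu_0$ be the Dirac measure at the neutral element, set $\nu := (1 - 2^{-k}) \nu_0 + \sum_{l \ge 1} \delta_l \nu_l$, and let $\mu$ be the image of $\nu$ under $s \mapsto sa$. Then $\mu$ is a probability measure which charges every point of $Na$, and $U(\mu) = U(\nu) U(a)$.

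	\emph{Step 2: An approximate orbit.}
	For $n_i \le n \le n_{i+1}$ we define
	\begin{align*}
		e_n := \cos \theta \; y_{i,n} + \sin \theta \; y_{i+1,n},
		\qquad \text{where} \quad
		\theta := (n - n_i) \delta_i \beta_i.
	\end{align*}
	For $n = n_{i+1}$ one has $\theta = \pi/2$, so the two definitions of $e_{n_{i+1}}$ agree. The sequence $(e_n)$ is orthonormal.

	Fix $n_i \le n < n_{i+1}$ and set, with the same angle $\theta$,
	\begin{align*}
		e_n' := \cos \theta \; y_{i,n+1} + \sin \theta \; y_{i+1,n+1}.
	\end{align*}
	This vector lies in one of the planes rotated by $R_i$, and it is fixed by $R_l$ for all $l \ne i$. Therefore, \eqref{eq:choices} yields
	\begin{align*}
		\norm{U(a) e_n - e_n'} \le 2 \delta_i^3
		\qquad \text{and} \qquad
		\norm{U(\nu) e_n' - (1-\delta_i) e_n' - \delta_i R_i e_n'} \le 2 \delta_i^3.
	\end{align*}
	The vector $e_{n+1}$ is obtained by rotating $e_n'$ in the same plane by the angle $\delta_i \beta_i$. We identify this plane with the complex numbers and use $\modulus{e^{\iu t} - 1 - \iu t} \le t^2/2$ to obtain
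	\begin{align*}
		\norm{(1-\delta_i) e_n' + \delta_i R_i e_n' - e_{n+1}}
		=
		\modulus{1 - \delta_i + \delta_i e^{\iu \beta_i} - e^{\iu \delta_i \beta_i}}
		\le
		\delta_i \beta_i^2
		\le
		3 \delta_i^3.
	\end{align*}
	Altogether, $\norm{U(\mu) e_n - e_{n+1}} \le 7 \delta_i^3$. Since $U(\mu)$ is a contraction, we conclude that
	\begin{align*}
		\norm{U(\mu)^n e_0 - e_n}
		\le
		\sum_{m=0}^\infty \norm{U(\mu) e_m - e_{m+1}}
		\le
		\sum_{i=1}^\infty \delta_i^{-2} \cdot 7 \delta_i^3
		\le
		\varepsilon
	\end{align*}
	for all $n \ge 0$.
\end{proof}

Assumption~(1) says that the vectors $x_{j,n}$ distinguish between $N$ and $Na$, although both sets are supposed to be dense. The following variant of Rokhlin's lemma makes this possible. Compact groups are endowed with their normalized Haar measure.

\begin{lemma}
	\label{lem:clock}
	Let $K$ be an abelian profinite group, let $\Gamma \subseteq K$ be a countable subgroup and let $\chi: \Gamma \to \bbZ$ be a non-zero homomorphism. There are locally constant functions $c_j: K \to \bbZ$ such that, for each $u \in \Gamma$, the measure of
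	\begin{align*}
		\{z \in K: \; c_j(z-u) \ne c_j(z) + \chi(u)\}
	\end{align*}
	tends to $0$ as $j \to \infty$.
\end{lemma}

\begin{proof}
	Let $\theta > 0$ be irrational. The continuous characters $K \to \bbR/\bbZ$ separate the points of $\Gamma$, so their restrictions are dense in the dual of the discrete group $\Gamma$. Hence, there are continuous characters $\gamma_l$ of $K$ such that $\gamma_l(u) \to -\theta \chi(u)$ in $\bbR/\bbZ$ for each $u \in \Gamma$. As $K$ is profinite, each $\gamma_l$ is locally constant and is uniformly distributed on a finite cyclic group. The orders of these groups tend to $\infty$, since $\theta\chi(u)$ is irrational for some $u$. So the distribution of $\gamma_l$ converges weakly to the Lebesgue measure.

	Represent $\gamma_l(z)$ by a number in $[0,1)$ and set $d_l(z) := \lfloor \gamma_l(z)/\theta \rfloor$. For fixed $u \in \Gamma$ we have $\gamma_l(z-u) = \gamma_l(z) + \theta \chi(u) + o(1)$ modulo $1$, uniformly in $z$. Thus, $d_l(z-u) = d_l(z) + \chi(u)$ unless $\gamma_l(z)$ is within $o(1)$ of $\theta\bbZ$ or within $\theta \modulus{\chi(u)} + o(1)$ of $\{0,1\}$. The exceptional set has measure at most $2\theta \modulus{\chi(u)} + o(1)$. Now let $\theta \to 0$ and take a diagonal sequence.
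\end{proof}

\subsection{Increasing unions of compact groups}

\begin{theorem}
	\label{thm:elliptic}
	Let $K$ be a metrizable abelian profinite group which is not a torsion group. Then $K$ is an open subgroup of a locally compact group $G$ which is an increasing union of compact open subgroups and has an action as in Corollary~\ref{cor:criterion}.
\end{theorem}

\begin{proof}
	\emph{Step 1: The group and the action.}
	Let $\Omega := \{0,1\}^{\bbN \times \bbZ \times \bbN}$, endowed with the coin tossing measure. For a finite set $J$ of coordinates, let $S_J$ be the group of all permutations of $\{0,1\}^J$. It acts on $\Omega$ by leaving the other coordinates unchanged. Let $S$ be the union of the groups $S_J$, and let $\Lambda$ be the countable discrete group of all locally constant maps $K \to S$. The group $K$ acts on $\Lambda$ by translation, with open stabilizers. So
	\begin{align*}
		G := \Lambda \rtimes K
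	\end{align*}
	is a locally compact group in which $K$ is open. For an open subgroup $K' \subseteq K$ and a finite set $J$, the maps $K/K' \to S_J$ form a finite $K$-invariant subgroup of $\Lambda$. It follows that $G$ is an increasing union of compact open subgroups.

	The formulas $\lambda \cdot (z,\omega) := (z, \lambda(z)\omega)$ for $\lambda \in \Lambda$ and $u \cdot (z,\omega) := (z+u,\omega)$ for $u \in K$ define a continuous and measure preserving action of $G$ on $K \times \Omega$. Averaging over $S_J$ amounts to integrating over the coordinates in $J$. So an invariant function does not depend on $\omega$, and is then constant by $K$-invariance. Hence, the action is ergodic.

	Let $D$ be a countable dense subgroup of $K$. Then $N := \Lambda \rtimes D$ is countable and dense in $G$. For $n \in \bbN$ and $d \in D$ the closed set $\{z \in K: nz = d\}$ has empty interior; otherwise $\{z : nz = 0\}$ would have finite index and $K$ would be a torsion group. By Baire's theorem, there is $a \in K$ such that $na \notin D$ for all $n \in \bbN$.

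	\emph{Step 2: Assumption~{\upshape(1)}.}
	Apply Lemma~\ref{lem:clock} to $\Gamma := D \oplus \bbZ a$ and $\chi(d + na) := n$. The coin tossing space $\{0,1\}^\bbN$ is isomorphic, modulo null sets, to $\bbR$ with the standard Gaussian measure. By applying such an isomorphism to the coordinates in $\{j\} \times \{n\} \times \bbN$, we obtain independent standard Gaussian variables $\xi_{j,n}$ on $\Omega$, which identify $\Omega$ with $\bbR^{\bbN \times \bbZ}$. Set
	\begin{align*}
		x_{j,n}(z,\omega) := \xi_{j,\, n + c_j(z)}(\omega).
	\end{align*}
	These functions are orthonormal in $L^2(\Omega)$ for each fixed $z$, and thus in $L^2(K \times \Omega)$. For $u \in \Gamma$, the number $\lVert U(u) x_{j,n} - x_{j,n+\chi(u)} \rVert^2$ is twice the measure of the set in Lemma~\ref{lem:clock}, so it tends to $0$. Each $\lambda \in \Lambda$ changes only finitely many coordinates of $\omega$, so it fixes $x_{j,n}$ for all large $j$. This shows~(1).

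	\emph{Step 3: Assumption~{\upshape(2)}.}
	We first note that the Koopman operator $W$ of any measure preserving transformation of $\Omega$ is a strong limit of convex combinations of Koopman operators of elements of $S$. Indeed, let $E_J$ be the conditional expectation with respect to the coordinates in $J$. Then $E_J W E_J$ is given by a doubly stochastic matrix on $\{0,1\}^J$. By the Birkhoff--von Neumann theorem it equals $Q_J E_J$ for a convex combination $Q_J$ of Koopman operators from $S_J$. For $f \in L^2(\Omega)$ we get
	\begin{align*}
		\norm{Q_J f - Wf} \le \norm{f - E_J f} + \norm{E_J W E_J f - Wf} \to 0
	\end{align*}
	as $J$ increases.

	Now let $V$, $R$ and $\eta$ be as in~(2). Partition $K$ into finitely many non-empty clopen sets $C$ on which all functions $c_j$ that occur in $V$ are constant. For $z \in C$, the map $v \mapsto v(z,\cdot)$ does not depend on $z$, and it identifies $V$ isometrically with the span $V_C$ of finitely many of the variables $\xi_{j,n}$. The standard Gaussian measure is invariant under orthogonal maps. So the operator on $V_C$ that corresponds to $R$ is the restriction of a Koopman operator $W$ as above. Hence, it can be approximated on $V_C$, up to $\eta$ in operator norm, by the average with respect to a probability measure $\nu_C$ on $S$.

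	The product $\nu$ of the measures $\nu_C$ is a probability measure on the set of those $\lambda \in \Lambda$ that are constant on each $C$. On the fibre over $z \in C$, the operator $U(\nu)$ acts as the average with respect to $\nu_C$. Integration over $z$ gives~(2).
\end{proof}

\subsection{A compactly generated group}

In the second construction we add a dilation, which produces all necessary rotations from finitely many of them.

\begin{theorem}
	\label{thm:compactly-generated}
	There is a compactly generated locally compact group $G$ which contains $\bbZ_2$ as an open subgroup and has an action as in Corollary~\ref{cor:criterion}.
\end{theorem}

\begin{proof}
	\emph{Step 1: The group and a representation.}
	Choose a transcendental number $t \in \bbQ_2$ with $\modulus{t}_2 = \frac12$. Let $G_1 := \bbQ_2 \rtimes \bbZ$, where the generator $\tau$ of $\bbZ$ acts on $\bbQ_2$ by multiplication with $t$. This group acts on $\bbQ_2 \times \bbZ$ by
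	\begin{align*}
		b \cdot (z,k) := (z + t^k b, k) \quad \text{for } b \in \bbQ_2,
		\qquad
		\tau \cdot (z,k) := (z,k-1).
	\end{align*}
	The action preserves the product of the Haar measure, normalized on $\bbZ_2$, and the counting measure. Let $U$ be the resulting representation on the real space $H := L^2\big(\bbQ_2 \times \bbZ; \ell^2(\bbN \times \bbZ)\big)$.

	For $m \in \bbZ$, let $H_m$ be the space of vectors fixed by the compact open subgroup $t^m \bbZ_2$. These spaces are infinite-dimensional, increase with $m$ and have dense union. They are invariant under $\bbQ_2$, and $U(\tau) H_m = H_{m+1}$. Let $O_m$ be the group of orthogonal operators on $H$ that are the identity on $H_m^\perp$. Its elements commute with $U(t^m \bbZ_2)$. The union of the groups $O_m$ is invariant under conjugation by $U(G_1)$. It is strongly dense in the orthogonal group $O(H)$, since each finite orthonormal system can be approximated by one that lies in some $H_m$.

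	There are $u_1, u_2 \in O_0$ that generate a strongly dense subgroup of $O_0$. Indeed, take an orthonormal basis $(b_k)_{k \in \bbZ}$ of $H_0$, let $u_1$ shift this basis, and let $u_2$ rotate $\operatorname{span}\{b_0,b_1\}$ by an irrational multiple of $\pi$. The closed group generated by them contains all rotations of all planes $\operatorname{span}\{b_k,b_{k+1}\}$, and hence the special orthogonal group of $\operatorname{span}\{b_{-r}, \dots, b_r\}$ for each $r$.

	Let $\Lambda \subseteq \bigcup_m O_m$ be the group generated by all $U(G_1)$-conjugates of $u_1$ and $u_2$. Its strong closure contains each $O_m$, so $\Lambda$ is strongly dense in $O(H)$. The group $G_1$ acts on $\Lambda$ by conjugation with open stabilizers; in particular, $\Lambda$ is countable. We give $\Lambda$ the discrete topology and set
	\begin{align*}
		G := \Lambda \rtimes G_1.
	\end{align*}
	This locally compact group contains $\bbZ_2$ as an open subgroup and is generated by $\bbZ_2 \cup \{\tau, u_1, u_2\}$. The representation extends to $G$ by $U(\lambda, g) := \lambda U(g)$.

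	Let $a := 1 \in \bbQ_2$, and let $N_1 \subseteq G_1$ be generated by $\tau$ and by $a \tau a^{-1} \tau^{-1} = 1-t \in \bbQ_2$. It contains the dense subgroup $(1-t)\bbZ[t,t^{-1}]$ of $\bbQ_2$, so it is dense in $G_1$. Hence, $N := \Lambda \rtimes N_1$ is countable and dense in $G$. Assumption~(2) of Theorem~\ref{thm:criterion} holds for every orthonormal family, since $\Lambda$ is strongly dense in $O(H)$.

	\emph{Step 2: Assumption~{\upshape(1)}.}
	As $t$ is transcendental, $\chi(q(t)) := q(1)$ defines a homomorphism from $\Gamma := \bbZ[t] \subseteq \bbZ_2$ to $\bbZ$. By Lemma~\ref{lem:clock}, after passing to a subsequence, there are locally constant functions $c_j: \bbZ_2 \to \bbZ$ such that $c_j(z - t^k) = c_j(z) + 1$ for all $1 \le k \le j$ and all $z$ outside a set of measure at most $1/j$. Let $(\xi_{j,n})$ be the canonical basis of $\ell^2(\bbN \times \bbZ)$ and set
	\begin{align*}
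		x_{j,n}(z,k) := j^{-1/2} \, \xi_{j,\, n + c_j(z)}
		\qquad \text{for } z \in \bbZ_2 \text{ and } 1 \le k \le j,
	\end{align*}
	and $x_{j,n}(z,k) := 0$ otherwise. This family is orthonormal, and
	\begin{align*}
		\norm{U(a) x_{j,n} - x_{j,n+1}}^2 \le \frac{2}{j},
		\qquad
		\norm{U(\tau) x_{j,n} - x_{j,n}}^2 = \frac{2}{j}.
	\end{align*}
	So~(1) holds for $a$ and for all $s \in N_1$.

	It remains to consider $s \in \Lambda$. Choose $m$ such that $s \in O_m$, and let $E_m$ be the orthogonal projection onto $H_m$. As $N_1 a$ is dense in $G_1$, it contains an element $g$ of $t^m \bbZ_2$. From $E_m U(g) = E_m$ we obtain $E_m(x_{j,n+1} - x_{j,n}) \to 0$ for each $n$. Therefore,
	\begin{align*}
		\limsup_{j \to \infty} \norm{E_m x_{j,n}}
		=
		\limsup_{j \to \infty} \Big\lVert E_m \frac{1}{r} \sum_{l=1}^{r} x_{j,n+l} \Big\rVert
		\le
		r^{-1/2}
	\end{align*}
	for every $r \in \bbN$. Hence, $\norm{U(s) x_{j,n} - x_{j,n}} \le 2 \norm{E_m x_{j,n}} \to 0$.

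	\emph{Step 3: The action.}
	The Gaussian construction provides a measure preserving action of $G$ on a standard probability space whose Koopman representation contains $U$, and this action is ergodic if $U$ has no non-zero finite-dimensional invariant subspace; see \cite[Appendix~A.7]{BHV} and \cite[Appendix~E]{Kechris}. The latter condition holds since $\Lambda$ is strongly dense in $O(H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-counter}]
	Apply Corollary~\ref{cor:criterion} to the group from Theorem~\ref{thm:elliptic} for $K = \bbZ_2$, and to the group from Theorem~\ref{thm:compactly-generated}.
\end{proof}

\begin{remark}
	The proof of Theorem~\ref{thm:criterion} uses new group elements for each quarter turn. We do not know whether there is a counterexample in which $\mu$ has compact support.
\end{remark}

\section{Groups on which aperiodicity implies convergence}
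\label{section:positive}

Throughout this section, $\mu$ is an aperiodic probability measure on a locally compact group $G$, and $U$ is a unitary representation of $G$ on a Hilbert space $H$. For $v \in H$ we write
\begin{align*}
	v_n := U(\mu)^n v.
\end{align*}
We split off the fixed vectors and pass to a cyclic subspace. So we may, and shall, assume that $H$ is separable and that $U$ has no non-zero fixed vector, and we have to show that $v_n \to 0$. The assertion about $L^p$ in Theorem~\ref{thm:main-positive} then follows by considering bounded functions first, as in the proof of Corollary~\ref{cor:criterion}.

We will use that the image of $\mu$ under a continuous homomorphism with dense range is again aperiodic. This holds since the preimage of a proper closed (normal) subgroup is a proper closed (normal) subgroup.

\subsection{Results for all groups}

Expanding the square shows that
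\begin{align}
	\label{eq:variance}
	\int_G \norm{U(g) v_n - v_{n+k}}^2 \dx \mu^k(g) = \norm{v_n}^2 - \norm{v_{n+k}}^2
\end{align}
for all $n \ge 0$ and $k \ge 1$. For $v \in H$ we consider the sets
\begin{align*}
	N_v & := \{s \in G: \; \norm{U(s) v_n - v_n} \to 0\}, \\
	A_v & := \{a \in G: \; \norm{U(a) v_n - v_{n+1}} \to 0\}.
\end{align*}

\begin{lemma}
	\label{lem:dense}
	For each $v \in H$, the set $N_v$ is a dense subgroup of $G$, the set $A_v$ is dense in $G$, and $v_n \to 0$ weakly.
\end{lemma}

\begin{proof}
	By summing~\eqref{eq:variance} for $k=1$ over $n$, we see that $\mu(A_v) = 1$. Clearly, $N_v$ is a subgroup, and $A_v = a N_v$ for each $a \in A_v$. For $a \in A_v$ and $s \in G$ one has
	\begin{align*}
		\norm{U(asa^{-1}) v_{n+1} - v_{n+1}} = \norm{U(s) v_n - v_n} + o(1),
	\end{align*}
	so $a$ normalizes $N_v$. The normalizer of $\overline{N_v}$ is thus a closed subgroup of full measure, and hence equals $G$. Since $\mu$ is supported by a coset of $\overline{N_v}$, strict aperiodicity gives $\overline{N_v} = G$. So the coset $A_v$ is dense, too. Finally, each weak limit point of $(v_n)$ is fixed by $N_v$, hence by $G$, and is thus $0$.
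\end{proof}

\begin{lemma}
	\label{lem:easy}
	Let $v \in H$. Each of the following conditions implies that $v_n \to 0$.
	\begin{enumerate}[label=\upshape(\alph*)]
		\item
		The group $G$ has an open torsion subgroup.

		\item
		One has $\sup_n \norm{U(g) v_n - v_n} \to 0$ as $g$ tends to the neutral element.
	\end{enumerate}
\end{lemma}

\begin{proof}
	In case~(a), the dense set $A_v$ contains an element of finite order $d$, so $v_{n+d} - v_n \to 0$. In case~(b) the same holds with $d=1$, since $A_v$ meets every neighbourhood of the neutral element. Set $w_m := \frac1m \sum_{k=0}^{m-1} v_{kd}$. Then $v_n - U(\mu)^n w_m \to 0$ for each $m$, so $\lim_n \norm{v_n} \le \norm{w_m}$. The sequence $(w_m)$ converges in norm by the mean ergodic theorem, and its limit is $0$ by Lemma~\ref{lem:dense}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-positive}{\upshape(c)} and of Corollary~\ref{cor:dichotomy}]
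	Part~(c) of the theorem is Lemma~\ref{lem:easy}(a), and it shows that~(ii) implies~(i) in the corollary. The converse follows from Theorem~\ref{thm:elliptic} and Corollary~\ref{cor:criterion}.
\end{proof}

The next lemma shows that a vector cannot escape along an infinite family of mutually orthogonal subspaces which are permuted by the group.

\begin{lemma}
	\label{lem:permutation}
	Let $H = \bigoplus_{i \in I} H_i$ be an orthogonal sum of non-zero closed subspaces. Assume that $G$ acts on $I$ without finite orbits and that $U(g) H_i = H_{gi}$ for all $g \in G$ and $i \in I$. Then $U(\mu)^n \to 0$ strongly.
\end{lemma}

\begin{proof}
	If $0 \ne v \in H_i$, then $U(g)v$ is not orthogonal to $v$ for $g$ close to the neutral element. So all stabilizers of the action on $I$ are open, and the permutation representation $\sigma$ on $\ell^2(I)$ is strongly continuous. It has no non-zero fixed vector. For $v \in H$, let $[v] \in \ell^2(I)$ be the family of the norms of the components of $v$. Then $[U(\mu)^n v] \le \sigma(\mu)^n [v]$ by the triangle inequality. Hence, it suffices to treat the case where $U = \sigma$ and $v$ is a canonical unit vector.

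	In this case each $v_n$ is a probability vector, and $v_{n+1}$ is an average of rearrangements of $v_n$. So, for each $k$, the sum of the $k$ largest entries of $v_n$ decreases with $n$. Consequently, the $k$-th largest entry of $v_n$ converges to a number $m_k \in [0,1/k]$.

	Suppose that $\norm{v_n}_2 \not\to 0$. Since $\norm{v_n}_2^2 \le \norm{v_n}_\infty$, we have $m_1 > 0$. So there are $k \in \bbN$ and $\theta > 0$ such that $m_k > \theta > m_{k+1}$. For all large $n$, the set $F_n := \{i \in I: v_n(i) > \theta\}$ has $k$ elements, and the entries of $v_n$ are uniformly bounded away from $\theta$. Thus, for each $a \in A_v$ there is an index $n_0$ such that
	\begin{align*}
		a F_n = F_{n+1} \qquad \text{for all } n \ge n_0.
	\end{align*}

	The identity component $G^0$ acts trivially on $I$, and $G/G^0$ has a compact open subgroup by van Dantzig's theorem. Its preimage is an open subgroup of $G$ all of whose orbits in $I$ are finite. By Lemma~\ref{lem:dense} we can choose $a \in A_v$ in this subgroup. Then all sets $F_n$ with $n \ge n_0$ lie in one finite subset of $I$. This contradicts the weak convergence of $(v_n)$ to $0$.
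\end{proof}

\subsection{Lie groups and their compact extensions}

We need two results from the literature. The first one is the solution of the concentration function problem \cite{JRW}; see also \cite{Jaworski}.

\begin{theorem}[Jaworski--Rosenblatt--Willis]
	\label{thm:jrw}
	Let $\nu$ be an aperiodic probability measure on a locally compact group $L$ which is not compact. Then $\sup_{g \in L} \nu^k(gC) \to 0$ as $k \to \infty$ for each compact set $C \subseteq L$.
\end{theorem}

The second one is the unipotent case of the Mautner phenomenon.

\begin{theorem}[Moore]
	\label{thm:moore}
	Let $L$ be a connected Lie group, and let $Y$ be an element of its Lie algebra such that $\ad Y$ is nilpotent. If a vector in a unitary representation of $L$ is fixed by $\exp(\bbR Y)$, then it is fixed by $\exp \frh$ for an ideal $\frh$ that contains $Y$.
\end{theorem}

Moore \cite[Theorem~1.1]{Moore} shows, for arbitrary $Y$, that the vector is fixed by $\exp \frh_0$, where $\frh_0$ is the smallest ideal modulo which $\Ad(\exp \bbR Y)$ is relatively compact. If $\ad Y$ is nilpotent, then $Y$ is central modulo $\frh_0$, so $\frh := \frh_0 + \bbR Y$ is an ideal. This gives the version above.

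\begin{proof}[Proof of Theorem~\ref{thm:main-positive}{\upshape(a)}]
	\emph{Step 1: Reduction to Lie groups.}
	The group $G$ permutes the isotypic components of the restriction of $U$ to $K$. Each orbit gives a $G$-invariant direct summand of $H$, and the infinite orbits are covered by Lemma~\ref{lem:permutation}. So we may assume that only finitely many irreducible representations of $K$ occur in $H$. Then $K_1 := K \cap \ker U$ is normal in $G$, and $K/K_1$ is a compact matrix group. As an extension of a Lie group by a Lie group, $G/K_1$ is a Lie group. Hence, we may assume that $G$ itself is a Lie group. Let $\frg$ be its Lie algebra.

	\emph{Step 2: Splitting along ideals.}
	For an ideal $\frk \subseteq \frg$, let $E_\frk$ be the orthogonal projection onto the vectors fixed by $\exp \frk$. It belongs to the von Neumann algebra generated by $U(G^0)$. It also commutes with $U(G^0)$, since $\exp \frk$ is invariant under conjugation by $G^0$. So these projections commute with each other, and $E_\frk E_\frl = E_{\frk + \frl}$. Set
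	\begin{align*}
		H_\frk := \{v \in E_\frk H: \; E_\frl v = 0 \text{ for all ideals } \frl \supsetneq \frk\}.
	\end{align*}
	If $\frl \not\subseteq \frk$ and $v \in H_\frk$, then $E_\frl v = E_{\frk + \frl} v = 0$. Thus, the spaces $H_\frk$ are mutually orthogonal. Downward induction on $\dim \frk$ shows that their orthogonal sum contains $E_\frk H$ for each $\frk$, and for $\frk = \{0\}$ we see that the sum is $H$. Moreover, $U(g) H_\frk = H_{\Ad(g)\frk}$. By Lemma~\ref{lem:permutation} we may therefore assume that
	\begin{align*}
		H = \bigoplus_{\frk \in I} H_\frk
	\end{align*}
	for a single finite orbit $I$ of ideals. We denote the components of $v \in H$ by $v^\frk$.

	The representation of $G^0$ on $H_\frk$ gives rise to a representation $U_\frk$ of the simply connected Lie group with Lie algebra $\frg/\frk$. By the definition of $H_\frk$, no non-zero vector of $H_\frk$ is fixed by $\exp \frh$ for a non-zero ideal $\frh$ of $\frg/\frk$. The adjoint representation induces a continuous homomorphism
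	\begin{align*}
		\rho: G \to \GL(W),
		\qquad \text{where} \quad
		W := \bigoplus_{\frk \in I} \frg/\frk.
	\end{align*}
	If $\Ad(g)\frk = \frl$, then $\rho(g)$ restricts to a Lie algebra isomorphism $\frg/\frk \to \frg/\frl$, and
	\begin{align}
		\label{eq:intertwining}
		U(g) \, U_\frk(\exp Y) = U_\frl\big(\exp \rho(g) Y\big) \, U(g)
		\qquad \text{on } H_\frk \text{ for all } Y \in \frg/\frk.
	\end{align}

	\emph{Step 3: Concentration of the random walk.}
	Suppose that $v_n \not\to 0$ for some $v \in H$. After rescaling, $\norm{v_n} \downarrow 1$. The dense subgroup $N_v$ acts transitively on $I$, since the stabilizers are open. It follows that $\lVert v_n^\frk \rVert - \lVert v_n^\frl \rVert \to 0$ for all $\frk, \frl \in I$, and so $\lVert v_n^\frk \rVert \to \modulus{I}^{-1/2} =: 3\delta$. Fix $m$ so large that $w := v_m$ satisfies
	\begin{align*}
		\lVert w^\frk \rVert > 2\delta \quad \text{for all } \frk \in I,
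		\qquad \text{and} \qquad
		\norm{w}^2 - 1 \le \delta^2/2.
	\end{align*}
	Consider the symmetric set $B := \{h \in G: \norm{U(h) w - w} \le 2\delta\}$. By~\eqref{eq:variance} and Chebyshev's inequality, the set of all $g$ with $\norm{U(g) w - v_{m+k}} \le \delta$ has $\mu^k$-measure at least $1/2$. If $g_k$ is one of its elements, then this set is contained in $g_k B$. Hence,
	\begin{align}
		\label{eq:concentration}
		\mu^k(g_k B) \ge 1/2 \qquad \text{for all } k \in \bbN.
	\end{align}

	\emph{Step 4: The set $\rho(B)$ is bounded.}
	Otherwise we can find $\frk, \frl \in I$, elements $h_j \in B$ with $\Ad(h_j) \frk = \frl$, and a sequence $Y_j \to 0$ in $\frg/\frk$ such that $\rho(h_j) Y_j$ converges to a non-zero element $Y$ of $\frg/\frl$. The operators $\ad (\rho(h_j) Y_j)$ and $\ad Y_j$ are similar, so $\ad Y$ is nilpotent.

	After passing to a subsequence, $U(h_j) w^\frk$ converges weakly to a vector $u \in H_\frl$. We have $\lVert u - w^\frl \rVert \le 2\delta$, so $u \ne 0$. For $t \in \bbR$, formula~\eqref{eq:intertwining} gives
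	\begin{align*}
		U(h_j) \, U_\frk(\exp t Y_j) \, w^\frk = U_\frl\big(\exp t \rho(h_j) Y_j\big) \, U(h_j) \, w^\frk.
	\end{align*}
	By the strong continuity of $U_\frk$ and $U_\frl$, the left hand side converges weakly to $u$ and the right hand side converges weakly to $U_\frl(\exp tY) u$. So $u$ is fixed by $\exp(\bbR Y)$. According to Theorem~\ref{thm:moore}, it is fixed by $\exp \frh$ for a non-zero ideal $\frh$ of $\frg/\frl$. This was excluded in Step~2.

	\emph{Step 5: Conclusion.}
	As $B$ is symmetric, Step~4 shows that $\rho(B)$ is relatively compact in $\GL(W)$. The image of $\mu$ is an aperiodic measure on the closure $L$ of $\rho(G)$ in $\GL(W)$. So~\eqref{eq:concentration} and Theorem~\ref{thm:jrw} imply that $L$ is compact.

	For $Y \in \frg$, the vector $U(\exp Y) v$ depends only on the image $\overline{Y}$ of $Y$ in $W$, and it tends to $v$ as $\overline{Y} \to 0$. The image of $\Ad(g^{-1}) Y$ is $\rho(g^{-1}) \overline{Y}$. Since $\rho(G)$ is bounded, it follows that
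	\begin{align*}
		\norm{U(\exp Y) U(g) v - U(g) v} = \norm{U\big(\exp \Ad(g^{-1}) Y\big) v - v} \to 0
	\end{align*}
	as $Y \to 0$, uniformly in $g \in G$. Each $v_n$ is an average of the vectors $U(g)v$, so Lemma~\ref{lem:easy}(b) applies and yields $v_n \to 0$. This is a contradiction.
\end{proof}

\subsection{Solvable groups}

For solvable groups we use a continuous analogue of the domination argument from the proof of Lemma~\ref{lem:permutation}.

\begin{proof}[Proof of Theorem~\ref{thm:main-positive}{\upshape(b)}]
	We use induction on the length of the closed derived series of $G$; for the trivial group there is nothing to show. Let $M$ be the last non-trivial term of this series, say the $d$-th one, where $d \ge 0$. It is a closed abelian normal subgroup, and the theorem holds for $G/M$ by the induction hypothesis. This takes care of the $G$-invariant subspace of $M$-fixed vectors. So we may assume that $M$ has no non-zero fixed vector.

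	By the spectral theorem for abelian groups we can write $H$ as a direct integral with respect to a probability measure $m$ on the dual group $\widehat M$, such that $s \in M$ acts on the fibre over $\gamma$ by multiplication with $\gamma(s)$. The trivial character has measure $0$. Since $M$ is normal, $m$ is quasi-invariant under the natural action of $G/M$ on $\widehat M$. The formula
	\begin{align*}
		\sigma(g) \varphi := \Big( \frac{\mathrm{d}(g_* m)}{\mathrm{d} m} \Big)^{1/2} \, \varphi \circ g^{-1}
	\end{align*}
	defines a strongly continuous unitary representation on $L^2(\widehat M, m)$ \cite[Appendix~A.6]{BHV}. It consists of positive operators and factors through $G/M$.

	For $v \in H$, let $[v] \in L^2(\widehat M, m)$ be the fibrewise norm of $v$. Then $[v]^2 \, m$ is the spectral measure of $v$, so $[U(g) v] = \sigma(g) [v]$. As the map $v \mapsto [v]$ is continuous and sublinear, we obtain
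	\begin{align*}
		[v_n] \le \sigma(\mu)^n [v] \qquad \text{for all } n \ge 0.
	\end{align*}
	The right hand side converges in $L^2$ by the induction hypothesis. Therefore, the functions $[v_n]^2$ are uniformly integrable, and a subsequence converges weakly in $L^1$ to a function $\psi \ge 0$ with $\int \psi \dx m = \lim_n \norm{v_n}^2$. For each $s \in N_v \cap M$ we have
	\begin{align*}
		\int_{\widehat M} \modulus{\gamma(s) - 1}^2 \psi(\gamma) \dx m(\gamma)
		=
		\lim_{n \to \infty} \norm{U(s) v_n - v_n}^2
		=
		0.
	\end{align*}
	Since $N_v$ is dense in $G$, its $d$-th derived subgroup is dense in $M$. So the equality holds for all $s$ in a countable dense subset of $M$, and $\psi$ vanishes at almost every non-trivial character. Hence, $\psi = 0$ and $v_n \to 0$.
\end{proof}

\end{document}
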